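\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[english]{babel}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Th}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Rem}[Lem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\tS}{\tilde S}
\newcommand{\tR}{\tilde R}
\newcommand{\tM}{\tilde M}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\mx}{\mathsf m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\fin}{\hfill$\Box$\par\medskip}

\begin{document}

\title{On numerically anticanonical divisors and the classification of bihermitian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

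\begin{abstract}
A compact bihermitian surface carries a numerically anticanonical divisor. When the first Betti number is odd, we determine exactly which surfaces, minimal or not, and which divisors occur. In particular we settle the open case of intermediate Kato surfaces, where the obstruction found by Apostolov and Dloussky turns out to be the only one. The main step is a Nakai--Moishezon criterion which describes all locally conformally K\"ahler classes, and hence all Lee classes, of Hopf surfaces, Kato surfaces and their blow-ups.
\end{abstract}

\tableofcontents

\section{Introduction}

A compact complex surface $S$ is of class VII if $b_1(S)=1$ and its Kodaira dimension is $-\infty$. It is of class VII$_0^+$ if in addition it is minimal and $b_2(S)>0$. The surfaces of class VII$_0^+$ which contain a global spherical shell are the Kato surfaces. A divisor $D$ is numerically anticanonical (NAC) if $mK_S+D$ is flat for some $m\ge1$.

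Dloussky \cite{D3} proved that a surface of class VII$_0^+$ with a NAC divisor is a Kato surface, and deduced a list of the possible bihermitian surfaces with odd first Betti number. A proof that the first statement holds without the NAC hypothesis has recently been announced \cite{O,Li}; we shall not use it. The second statement gives necessary conditions only, and it has remained open which surfaces really occur \cite{FP2,AD3}. Our main result, Theorem \ref{ThB}, replaces it by a necessary and sufficient condition.

Suppose that the minimal model of $S$ is a Hopf or a Kato surface. Let $\tS\to S$ be the infinite cyclic covering and $\gamma$ the generator of its deck group which corresponds to a contraction. A function or a tensor $\tau$ on $\tS$ has {\bf weight} $c$ if $\gamma^*\tau=c\tau$. We write $H^2(S,\RR_c)$ for the de Rham cohomology of real forms of weight $c>0$. A locally conformally K\"ahler (LCK) structure on $S$ is given by a K\"ahler form on $\tS$ of some weight $c>0$, and to give $c$ is to give its Lee class. The invariant $k(S)\ge1$ is recalled in Remark \ref{Term}. In Section 3 we prove:

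\begin{Th}\label{ThA}
Let $S$ be a surface whose minimal model is a Hopf or a Kato surface. For $c>0$ and $\alpha\in H^2(S,\RR_c)$ the following conditions are equivalent:
\begin{description}
\item{i)} $\alpha$ contains a K\"ahler form,
\item{ii)} $\alpha$ contains a form which tames the complex structure,
\item{iii)} $c<1/k(S)$, and $\int_C\alpha>0$ for every compact curve $C\subset\tS$.
\end{description}
Such classes exist for every $c<1/k(S)$. Hence the weights of the LCK structures of $S$ form exactly the interval $(0,1/k(S))$.
\end{Th}

Brunella \cite{Br} constructed LCK structures of arbitrarily small weight on Kato surfaces. Apostolov and Dloussky \cite{AD3} showed that the weights of taming forms make up an interval $(0,c_0)$ with $c_0\le 1/k(S)$, with equality for Hopf and Enoki surfaces. They asked whether the bound is always sharp, and whether on Kato surfaces LCK structures give the same interval. Theorem \ref{ThA} answers both questions positively.

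The proof rests on two observations. First, for $c<1/k(S)$ the rational curves of a Kato surface support an effective real divisor of weight $c$ which is positive on each of them, although their ordinary intersection matrix is negative semi-definite. Second, a potential of this divisor can be glued to a convex function of the Green function.\\

In Section 4 we turn to bihermitian surfaces. A {\bf bihermitian structure} on $S=(M,J_1)$ consists of a conformal class $[g]$ and a second complex structure $J_2$, such that $J_1$ and $J_2$ are orthogonal, define the same orientation, and $J_2\ne\pm J_1$ at some point. The commutator $[J_1,J_2]$ defines a holomorphic section of $K_S^{-1}$ twisted by a flat line bundle \cite{AGG}. Its zero divisor, which is NAC, will be called the {\bf divisor of the structure}.

\begin{Th}\label{ThB}
Let $S$ be a compact complex surface with odd first Betti number and let $D\ge0$ be a divisor. Then $D$ is the divisor of a bihermitian structure on $S$ if and only if the minimal model of $S$ is a Hopf or a Kato surface and one of the following holds:
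\begin{description}
\item{a)} $D$ is anticanonical and has at least two connected components,
\item{b)} the inverse image of $-D$ in $\tS$ is the divisor of a meromorphic $2$-form of real weight $c$, with $0<c<1/k(S)$.
\end{description}
\end{Th}

\begin{Cor}\label{CorList}
The minimal surfaces with odd first Betti number which carry a bihermitian structure are exactly
\begin{itemize}
\item the Hopf surfaces whose fundamental group is diagonal in suitable coordinates, or which have a divisor as in b),
\item all parabolic Inoue surfaces,
\item all even Inoue--Hirzebruch surfaces,
\item the intermediate surfaces whose germ $(\lambda z_1z_2^s+P(z_2),z_2^k)$ satisfies
$$(k-1)\mid s,\qquad \lambda\in\RR,\qquad 0<\lambda<1/k^2.$$
\end{itemize}
The non-minimal ones are obtained from a minimal pair $(S,D)$ as in Theorem \ref{ThB} by repeatedly blowing up a point of $D$ and replacing $D$ by its total transform minus the exceptional curve.
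\end{Cor}

For instance, the surface with $b_2=2$ defined by $(\lambda z_1z_2+z_2,z_2^2)$ is bihermitian if and only if $0<\lambda<1/4$. When $b_1$ is even, the necessary and sufficient condition is $H^0(S,K_S^{-1})\ne0$ \cite{AGG,Go}. The list of compact complex surfaces with a bihermitian structure is therefore complete.

Several parts of Theorem \ref{ThB} were known. The necessary conditions come from \cite{AGG,A,D3,AD1,AD3}. Existence was proved for Hopf surfaces in \cite{P,AD1,ABD,SU}, for even Inoue--Hirzebruch surfaces in \cite{FP1}, and for parabolic Inoue surfaces with real parameter in \cite{L2,FP1,FP2}. The passage from LCK to bihermitian structures is due to Apostolov, Bailey and Dloussky \cite{ABD}, and the blow-up construction to Cavalcanti and Gualtieri \cite{CG}; we include a short common proof of these two steps. The new cases are the intermediate surfaces, on which no bihermitian structure was known, the parabolic Inoue surfaces with arbitrary parameter, and the blow-ups of both. The parabolic case needs only a small variation on a construction of LeBrun (see however Remark \ref{RemFP}). It also gives the converse, in class VII$_0^+$, of the anti-self-dual statement of \cite{D3}:

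\begin{Cor}\label{CorASD}
A surface of class VII$_0^+$ carries an anti-self-dual bihermitian structure if and only if it is a parabolic Inoue surface or an even Inoue--Hirzebruch surface.
\end{Cor}

We do not treat the anti-self-dual problem for non-minimal surfaces.

\begin{Rem}\label{Term}{\rm
We use the following terminology. A Kato surface with $b_2=n$ is associated to a contracting germ $F$ of $(\CC^2,0)$, which has one of three normal forms \cite{D1,D2,Fa,OT}. Below, $P$ is a polynomial with $P(0)=0$.\\
1) {\bf Enoki surfaces}: $F(z)=(t^nz_1z_2^n+P(z_2),tz_2)$ with $0<|t|<1$. We put $k(S)=1$. Those which contain an elliptic curve are the {\bf parabolic Inoue surfaces} $S_{n,t}$, given by $P=0$.\\
2) {\bf Intermediate surfaces}: $F(z)=(\lambda z_1z_2^s+P(z_2),z_2^k)$ with $k\ge2$, $s\ge1$ and $\lambda\in\CC^*$. We put $k(S)=k$.\\
3) {\bf Inoue--Hirzebruch surfaces}: $F$ is monomial. Its matrix of exponents has determinant $1$ ({\bf even} case) or $-1$ ({\bf odd} case), and has a power with positive entries. We denote by $k(S)>1$ its spectral radius.\\
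For Hopf surfaces we put $k(S)=1$. For a non-minimal surface, $k(S)$ is that of the minimal model.}
\end{Rem}

{\bf In Sections 2 and 3 the minimal model of $S$ is a Hopf or a Kato surface}, and $k=k(S)$. Weights are real and positive unless the contrary is stated.

\section{Green functions and automorphic divisors}

Let $R$ be the union of the rational curves of $S$. Its inverse image $\tR$ is the union of the compact curves of $\tS$. These are smooth rational curves with normal crossings, and $\gamma$ permutes them freely with finitely many orbits. We denote by $L_c$ the flat holomorphic line bundle on $S$ whose sections are the functions of weight $c$.

\subsection{Automorphic functions on the cyclic covering}

If $S$ is a Hopf surface, $\pi_1(S)$ acts on $\CC^2$ and has a central subgroup of finite index generated by a contraction
$$F(z)=(\alpha_1z_1+\mu z_2^m,\alpha_2z_2),\qquad 0<|\alpha_1|\le|\alpha_2|<1,\quad \mu(\alpha_1-\alpha_2^m)=0.$$
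If $\mu\ne0$, the surface contains only one curve \cite{Ko}. The contraction $F$ induces a positive power of $\gamma$.

If $S$ is a Kato surface, we use the following description \cite{D1}. There are a ball $\BB$, on which $F$ is a contraction, an open set $W\subset\tS$ and a holomorphic map $\varpi:W\to\BB$ such that
$$\gamma(W)\subset W,\qquad \bigcup_{j\ge0}\gamma^{-j}(W)=\tS,\qquad \varpi\circ\gamma=F\circ\varpi.$$
The map $\varpi$ is an isomorphism over $\BB\setminus\{0\}$, and $\varpi^{-1}(0)$ is the union of the compact curves contained in $W$. After shrinking $\BB$, the coordinates of Remark \ref{Term} are defined on $\BB$ and satisfy $|z_j|<1$. A point $x\in W$ lies in $\tR$ if and only if some iterate of $F$ sends $\varpi(x)$ to $0$. Hence $W\cap\tR$ is the inverse image of $\{z_2=0\}$, or of $\{z_1z_2=0\}$ in the Inoue--Hirzebruch case. Using $|\varpi\circ\gamma^j|^2$ with $j$ large, we also see that
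\begin{equation}\label{stein}
\begin{array}{c}
\mbox{every compact subset of $\tS\setminus\tR$ has a neighbourhood which carries}\\
\mbox{a smooth positive strictly plurisubharmonic function.}
\end{array}
\end{equation}

\begin{Lem}\label{Hartogs}
Let $c\in\CC$ with $|c|\ge1$. On $\tS$, a holomorphic function of weight $c$ is constant and a holomorphic $2$-form of weight $c$ is zero. In particular $H^2(S,L_{c'})=0$ for $0<c'\le1$.
\end{Lem}
\pf Let $\tau$ be the $2$-form, or the differential of the function. By Hartogs' theorem we may assume that $S$ is minimal, and $\tau$ defines a holomorphic form $\tau_0$ near $0\in\CC^2$ with $F^*\tau_0=c^l\tau_0$ for some $l\ge1$. Since $F^j\to0$ locally uniformly, $(F^j)^*\tau_0\to0$. Hence $\tau_0=0$. The last assertion follows by Serre duality.\fin

Let $S$ be a Kato surface. Its {\bf Green function} $G$ (cf.\ \cite{DO}) is defined on $W$ as the pull-back of $\log|z_2|$. In the Inoue--Hirzebruch case one takes instead $\mu_1\log|z_1|+\mu_2\log|z_2|$, where $(\mu_1,\mu_2)$ is a positive left eigenvector of the matrix of exponents. It satisfies
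$$G\circ\gamma=G+\log|t|\quad\mbox{if }k=1,\qquad G\circ\gamma=kG\ \mbox{ and }\ G<0\quad\mbox{if }k>1,$$
and these relations extend it to $\tS$. Let $f_C$ denote a local equation of a compact curve $C$. Locally $G$ is the sum of a pluriharmonic function and of $\sum m_C\log|f_C|$, where $m_C>0$ for every $C\subset\tR$. For $0<c<1$ put
$$h_c=e^{aG},\ \ |t|^a=c\quad\mbox{if }k=1,\qquad\quad h_c=(-G)^{-a},\ \ k^{-a}=c\quad\mbox{if }k>1.$$
Then $h_c$ is a continuous plurisubharmonic function of weight $c$ which vanishes exactly on $\tR$. On $\tS\setminus\tR$ the form $\ddb h_c$ is a positive multiple of $i\partial G\wedge\bar\partial G$. Its kernel is
$$\mathcal E=\{\xi\in T^{1,0}(\tS\setminus\tR)\mid\partial G(\xi)=0\},$$
and $\mathcal E$ is $\gamma$-invariant. Since $G$ is pluriharmonic outside $\tR$, for all smooth functions $\rho$ and $v$ we have
\begin{equation}\label{leaf}
\ddb\bigl(\rho(G)\,v\bigr)=\rho(G)\,\ddb v\qquad\mbox{on }\mathcal E.
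\end{equation}

For Hopf surfaces the following known fact is used instead.

\begin{Lem}[\cite{GO,AD2}]\label{HopfPot}
If $S$ is a Hopf surface and $0<c<1$, there is a smooth strictly plurisubharmonic function $h_c$ of weight $c$ on $\tS$.
\end{Lem}
\pf By averaging it is enough to treat primary surfaces. Let $F$ be diagonal, put $a_j=-\log|\alpha_j|$, and define $r(z)$ by $\sum_j|z_j|^2e^{-2a_jr}=1$. Then $r\circ F=r-1$ and $dr\neq0$. The function $r$ is convex in $(\log|z_1|,\log|z_2|)$, hence plurisubharmonic, and its level sets are ellipsoids. Therefore $h_c=c^{-r}$ is strictly plurisubharmonic.

Write this function as $\sum_{j\in\ZZ} c^{-j}v\circ F^j$, with $v$ of compact support in $\CC^2\setminus\{0\}$. The same sum is still strictly plurisubharmonic when the coefficient $\mu$ of $F$ is small, and $\mu$ can be made small by rescaling $z_1$.\fin

The next lemma is the obstruction of Apostolov and Dloussky.

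\begin{Lem}[\cite{AD2,AD3}]\label{Obstr}
If $\tS$ carries a positive definite $(1,1)$-form $\omega$ of weight $c$ with $\partial\bar\partial\omega=0$, then $c=1$ or $c<1/k$.
\end{Lem}
\pf Let $f$ be plurisubharmonic of weight $1/c$. The positive measure $\ddb f\wedge\omega$ descends to $S$, where it has mass zero by Stokes' theorem. So $f$ is pluriharmonic. If $c>1$, the function $f=h_{1/c}$, pulled back from the minimal model, gives a contradiction. If $1/k\le c<1$, write $1/c=k^a$ with $0<a\le1$ and take $f=-(-G)^a$. This is a convex increasing function of $G$, and it is not pluriharmonic since it has poles.\fin

\subsection{Automorphic divisors which are positive on all curves}

\begin{Def}
A {\bf divisor of weight $c$} is a sum $Z=\sum a_CC$ over the compact irreducible curves of $\tS$, with $a_C\in\RR$ and $a_{\gamma(C)}=c\,a_C$. A {\bf potential} of $Z$ is a smooth real function $\psi$ of weight $c$ on $\tS\setminus\tR$ such that, locally on $\tS$, the function $\psi+\sum a_C\log|f_C|^2$ extends smoothly.
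\end{Def}

Potentials exist, by a partition of unity on $S$. The form $\ddb\psi$ extends to a smooth closed $(1,1)$-form $\omega(\psi)$ of weight $c$ on $\tS$, and $\int_C\omega(\psi)=2\pi\,Z\cdot C$ by the Poincar\'e--Lelong formula. The class $\{Z\}\in H^2(S,\RR_c)$ of $\omega(\psi)/2\pi$ does not depend on $\psi$.

\begin{Prop}\label{Ample}
Let $S$ be a Kato surface and $0<c<1/k$. There is a divisor $Z=\sum a_CC$ of weight $c$ such that $a_C>0$ and $Z\cdot C>0$ for every compact irreducible curve $C\subset\tS$.
\end{Prop}
\pf 1) The connected components of $R$ may be treated separately. Let $C_1,\dots,C_r\subset\tS$ be lifts of the curves of one of them. For $c>0$ consider the matrix $A(c)$ with entries
$$A(c)_{il}=\sum_{j\in\ZZ}c^j\;C_i\cdot\gamma^j(C_l).$$
The sums are finite, and $A(1/c)$ is the transpose of $A(c)$. If $Z$ has weight $c$ and $a=(a_{C_1},\dots,a_{C_r})$, then $Z\cdot C_i=(A(c)a)_i$.

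Fix $\nu>\max_i(-C_i^2)$. The entries of $A(c)+\nu I$ are Laurent polynomials in $c$ with non-negative coefficients, and this matrix is irreducible by connectedness. By the Perron--Frobenius theorem, its spectral radius $\varrho(c)$ is a simple eigenvalue, and it is the only eigenvalue with a positive eigenvector. It is enough to prove that $\varrho(c)>\nu$ for $c<1/k$, since the positive eigenvector $a$ then satisfies $A(c)a=(\varrho(c)-\nu)a>0$.

2) The function $\ell(x)=\log\varrho(e^x)$ is even and real analytic. It is convex, by Kingman's argument \cite{Ki}: the sum $\Sigma_m(x)$ of the entries of $(A(e^x)+\nu I)^m$ is a positive combination of exponentials, hence log-convex, and $\ell=\lim\frac1m\log\Sigma_m$.

Each component of $R$ contains a cycle of rational curves, which lifts to infinite chains. So $C_1$ is joined to some $\gamma^j(C_1)$, $j\ne0$, by a chain of curves, say in $m$ steps. The first diagonal entry of $(A(c)+\nu I)^m$ is then at least $c^j$, whence $\varrho(c)^m\ge c^j$ for all $c>0$. Thus $\ell$ is not constant. Being even, convex and analytic, it is strictly increasing on $[0,\infty)$.

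3) The divisor $\sum m_CC$ of the Green function has weight $k$ and positive coefficients. Its intersection with every compact curve is zero, because its current of integration is a multiple of $\ddb G$. So $A(k)$ has a positive null vector, that is $\varrho(k)=\nu$. For $c<1/k$ we get $\varrho(c)=\varrho(1/c)>\varrho(k)=\nu$.\fin

The following elementary fact will be used several times.

\begin{Lem}\label{Compact}
Let $a$ and $b$ be continuous fields of quadratic forms of the same weight, over a closed $\gamma$-invariant subset of a cyclic covering of a compact manifold. Suppose that $a\ge0$, and that $b>0$ on the non-zero vectors of $\ker a$. Then there is $\eps_0>0$ such that
$$a+\eps b\ \ge\ \frac{\eps}{\eps_0}(a+\eps_0b)\ >\ 0\qquad\mbox{for }0<\eps\le\eps_0.$$
\end{Lem}
\pf Use a metric of the same weight. Then $a$ and $b$ are functions on the unit sphere bundle modulo $\gamma$, which is compact, and $a$ has a positive lower bound on $\{b\le0\}$. This gives $\eps_0$. The first inequality follows from $a\ge0$.\fin

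\begin{Lem}\label{NearR}
Let $\eta$ be a closed real $(1,1)$-form of weight $c$ with $\int_C\eta>0$ for every compact curve $C\subset\tS$. There is a smooth function $\varphi$ of weight $c$ such that $\eta+\ddb\varphi$ is positive definite on an invariant neighbourhood of $\tR$.
\end{Lem}
\pf All choices are made on representatives of the $\gamma$-orbits and extended with weight $c$. On each irreducible $C$ choose $\varphi_C$ with $\eta_{|C}+\ddb\varphi_C>0$.

At a double point $x\in C\cap C'$ take coordinates $(z,w)$ with $C=\{w=0\}$ and $C'=\{z=0\}$. Let $\rho$ be a cut-off function with small support, equal to $1$ near $0$. Add $\eps\rho(z)\log(|z|^2+\delta)$ to $\varphi_C$ and $\eps\rho(w)\log(|w|^2+\delta')$ to $\varphi_{C'}$. For a small fixed $\eps>0$, positivity on $C$ and $C'$ is preserved for all $\delta,\delta'\in(0,1]$. Fix the ratio $\delta/\delta'$ so that $\varphi_C(x)=\varphi_{C'}(x)$. The complex Hessian at $x$ of
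$$\varphi_C(z)+\varphi_{C'}(w)-\varphi_C(x)$$
is diagonal, with entries $\eps/\delta+O(1)$ and $\eps/\delta'+O(1)$. For $\delta$ small, its sum with $\eta$ is positive definite at $x$.

By a partition of unity there is a smooth function $\varphi_0$ of weight $c$ which restricts to $\varphi_C$ on each $C$ and is given by the above formula near the double points. Then $\eta+\ddb\varphi_0$ is positive on the Zariski tangent spaces of $\tR$. Let $q$ be a function of weight $c$ which is locally a smooth positive multiple of $|f|^2$, where $f$ is a reduced equation of $\tR$. Along $\tR$ the form $\ddb q$ is semi-positive, and its kernel is the Zariski tangent space. By Lemma \ref{Compact}, we may take $\varphi=\varphi_0+Tq$ with $T$ large.\fin

\section{Locally conformally K\"ahler classes}

\subsection{K\"ahler potentials on Kato surfaces}

In this subsection $S$ is a Kato surface, $0<c<1/k$, $h=h_c$, and $Z$ is given by Proposition \ref{Ample}.

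We need a regularized maximum which preserves weights. Let $\chi$ be a smooth convex function with $\chi(x)=1$ for $x\le1/2$ and $\chi(x)=x$ for $x\ge3/2$. Put
$$\mx(x,y)=y\,\chi(x/y),\qquad x\in\RR,\ y>0.$$
The function $\mx$ is positive, convex and homogeneous of degree one. Its partial derivatives $\mx_x$ and $\mx_y$ are non-negative and never vanish together. By convexity,
\begin{equation}\label{max}
\ddb\,\mx(f_1,f_2)\ \ge\ \mx_x\,\ddb f_1+\mx_y\,\ddb f_2 .
\end{equation}

\begin{Prop}\label{Potential}
The divisor $Z$ has a positive potential $u$ such that $\omega(u)$ is a K\"ahler form on $\tS$.
\end{Prop}
\pf 1) By Lemma \ref{NearR}, $Z$ has a potential $\psi$ such that $\omega(\psi)>0$ on an invariant open neighbourhood $U$ of $\tR$. The function $\psi/h$ descends to $S\setminus R$. It tends to $+\infty$ along $R$, because all the coefficients of $Z$ are positive. It is bounded outside $U$, so for every large $T$ we have $\{\psi\ge Th/2\}\subset U$. Put
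$$\psi_T=\mx(\psi,Th),\qquad Q_T=\{\psi\le 3Th/2\}.$$
The set $Q_T$ is closed in $\tS$, invariant and disjoint from $\tR$. Outside $Q_T$ we have $\psi_T=\psi$, so $\psi_T$ is a positive potential of $Z$.

We apply (\ref{max}). A point where $\mx_x>0$ lies in $U$, and $\omega(\psi_T)$ is positive definite there. At a point where $\mx_x=0$, the form $\omega(\psi_T)$ dominates a positive multiple of $\ddb h$. Hence $\omega(\psi_T)\ge0$ on $\tS$, and its null vectors lie over $Q_T$ and belong to $\mathcal E$.

2) Fix $T$. We construct a function $w\ge0$ of weight $c$, vanishing near $\tR$, such that $\ddb w>0$ on $\mathcal E$ over $Q_T$. Let $\rho\ge0$ be a smooth function with compact support in $(0,\infty)$, positive on $[c,1]$. Since $Q_T$ is compact modulo $\gamma$ and $h\circ\gamma=ch$, the set $Q_T\cap h^{-1}(\operatorname{supp}\rho)$ is compact. By (\ref{stein}) there is a smooth $v\ge0$, with compact support in $\tS\setminus\tR$, which is strictly plurisubharmonic near this set.

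Let $w_0=\rho(h)v$. By (\ref{leaf}), the restriction of $\ddb w_0$ to $\mathcal E$ is non-negative over $Q_T$, and positive over $Q_T\cap\{c\le h\le1\}$. Every orbit in $Q_T$ meets the latter set. So the locally finite sum
$$w=\sum_{j\in\ZZ}c^{-j}\,w_0\circ\gamma^j$$
has the required properties.

3) By Lemma \ref{Compact}, $u=\psi_T+\eps w$ is the desired potential for small $\eps>0$.\fin

This already gives LCK structures of every weight $c<1/k$. To reach every cohomology class, we show that the K\"ahler form can be made arbitrarily large away from the curves without changing its class.

\begin{Prop}\label{Large}
Let $Q\subset\tS$ be closed, invariant and disjoint from $\tR$. Let $\eta$ be a real $(1,1)$-form of weight $c$ and let $\delta>0$. Then $\delta\{Z\}$ contains a K\"ahler form $\omega$ such that $\omega+\eta>0$ over $Q$.
\end{Prop}
\pf Rescaling $\eta$, we may assume that $\delta=4\pi$. Choose $c'$ with $c<c'<1/k$, and let $u$ and $u'$ be the potentials given by Proposition \ref{Potential} for the weights $c$ and $c'$. The positive function $u''=h_{c/c'}\,u'$ has weight $c$, and $\ddb u''>0$ on $\mathcal E$ by (\ref{leaf}). Both $u$ and $u'$ have logarithmic poles with positive coefficients along all the compact curves. Hence $u'/u$ is locally bounded near $\tR$, and $u''/u\to0$ along $\tR$.

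Put $v=\mx(u,T'u'')$. Take $T'$ so large that $v=T'u''$ near $Q$, and that $\ddb v+\eta>0$ on $\mathcal E$ over $Q$. By (\ref{max}), $\ddb v>0$ on $\mathcal E$ everywhere. Moreover $v=u$ outside a closed invariant set $Q'\supset Q$ disjoint from $\tR$. So $v$ is a potential of $Z$, and $\omega(v)>0$ outside $Q'$.

For $T$ large, the semi-positive form $\omega(\psi_T)$ of the previous proof equals $T\,\ddb h$ over $Q'$. By Lemma \ref{Compact}, for $T$ large the form $\omega=\omega(v)+\omega(\psi_T)$ satisfies $\omega>0$ over $Q'$ and $\omega+\eta>0$ over $Q$. It is also positive outside $Q'$, and its class is $4\pi\{Z\}$.\fin

\subsection{The Nakai--Moishezon criterion}

\noindent Proof of Theorem \ref{ThA}: The implication $i)\Rightarrow ii)$ is clear.

$ii)\Rightarrow iii)$ A taming form has positive integral on every compact curve. Its $(1,1)$-part is positive definite and $\partial\bar\partial$-closed, so $c=1$ or $c<1/k$ by Lemma \ref{Obstr}. If $c=1$, the form descends to $S$ and has positive square. This is impossible since $b^+(S)=0$.

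$iii)\Rightarrow i)$ Let $\Pi:S\to S_0$ be the map onto the minimal model. Put $\kappa=\{Z\}$ if $S_0$ is a Kato surface, and $\kappa=0$ if it is a Hopf surface. There are finitely many compact curves modulo $\gamma$, so for small $\delta>0$ the class $\alpha-\delta\Pi^*\kappa$ is positive on all of them.

This class has a representative $\eta$ of type $(1,1)$. Indeed, by Lemma \ref{Hartogs} the $(0,2)$-part of any representative is $\bar\partial\xi$ with $\xi$ of weight $c$, and we subtract $d(\xi+\bar\xi)$. By Lemma \ref{NearR} we may assume that $\eta>0$ on an invariant open neighbourhood $U$ of $\tR$.

The set $\tR$ contains the exceptional curves. Hence $\Pi$ is an isomorphism near $Q=\tS\setminus U$, and the image of $Q$ meets no compact curve of $\tS_0$. There is a K\"ahler form $\omega$ in $\delta\kappa$ such that $\Pi^*\omega+\eta>0$ over $Q$: use Proposition \ref{Large} in the Kato case, and a large multiple of $\ddb h_c$ in the Hopf case. Then $\Pi^*\omega+\eta$ is positive on $Q$ and on $U$, and it represents $\alpha$.

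Finally, let $c<1/k$. On $S_0$ the class $\kappa$ satisfies $iii)$. Suppose that $\alpha$ satisfies $iii)$ on some surface, let $\Pi$ be the blow-up of one point, and let $E$ be a lift of the exceptional curve. Then $\Pi^*\alpha-\eps\{\sum_jc^j\gamma^j(E)\}$ satisfies $iii)$ for small $\eps>0$. By induction such classes exist on $S$.\fin

\section{On the existence of bihermitian structures}

\subsection{Pairs of meromorphic forms}

Let $M$ be a compact $4$-manifold with $b_1(M)=1$, let $\tM$ be its infinite cyclic covering, and let $([g],J_1,J_2)$ be a bihermitian structure. We recall the following facts from \cite{AGG} (see also \cite{A,D3}).
\begin{itemize}
\item One has $J_1J_2+J_2J_1=-2p\,{\rm Id}$ for a function $p$ with $|p|\le1$, and $p=\pm1$ exactly where $J_2=\pm J_1$.
\item The sum of the two Lee forms is closed. So on $\tM$ the conformal class contains a metric $g$, unique up to a constant, whose Lee forms are opposite. It has a weight $c>0$, which we call the {\bf weight of the structure}.
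\item For this metric and for $j=1,2$, the bivector $[J_1,J_2]g^{-1}$ is the real part of a $J_j$-holomorphic bivector.
\end{itemize}
The endomorphism $N=\frac12[J_2,J_1]$ satisfies
$$N^2=-(1-p^2)\,{\rm Id},\qquad NJ_1=pJ_1-J_2,\qquad NJ_2=J_1-pJ_2 .$$
Put
$$\Theta_g=\frac{g(N\cdot,\cdot)}{1-p^2},\qquad \Omega_j=\Theta_g(J_j\cdot,\cdot)+i\,\Theta_g .$$
Up to constants, the $\Omega_j$ are the inverses of the two holomorphic bivectors. So $\Omega_j$ is a $J_j$-meromorphic $2$-form of weight $c$, without zeros and with polar set $\{p^2=1\}$. The polar divisor of $\Omega_1$ is the inverse image of the divisor of the structure. With $\omega_j=g(J_j\cdot,\cdot)$, the identities for $N$ give
\begin{equation}\label{ident}
\re\Omega_2(X,J_1X)=g(X,X),\qquad \Omega_2-\Omega_1=\frac{\omega_1+\omega_2}{1+p}.
\end{equation}

\begin{Prop}\label{Nec}
The conditions of Theorem \ref{ThB} are necessary. The weight of the structure is $1$ in case a), and is smaller than $1/k(S)$ in case b).
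\end{Prop}
\pf By \cite{A}, a compact bihermitian surface $S$ with $b_1$ odd is of class VII. The form $\Omega_1$ descends to a meromorphic form without zeros on the covering of the minimal model $S_0$. Since $\Omega_1$ itself has no zeros, the blown-up points lie on the successive polar divisors.

If $b_2(S_0)>0$, then $S_0$ has a NAC divisor, so it is a Kato surface \cite{D3}. If $b_2(S_0)=0$, it is a Hopf or an Inoue--Bombieri surface \cite{T}. In the latter case $S_0$ has no curve, so $S=S_0$; but Inoue--Bombieri surfaces have no bihermitian structure \cite{AD1}.

By (\ref{ident}), on a dense open set $\omega_1$ is the $(1,1)$-part of the closed form $\re\Omega_2$. Hence $\partial\bar\partial\omega_1=0$, and Lemma \ref{Obstr} gives $c<1/k(S)$ or $c=1$. In the first case b) holds. In the second case $D$ is anticanonical. If its support $\{p=1\}\cup\{p=-1\}$ were empty or connected, we could assume $p>-1$ everywhere, changing the sign of $J_2$ if necessary. Then $(\omega_1+\omega_2)/(1+p)$ would be a non-zero closed self-dual form on $S$, whereas $b^+(S)=0$.\fin

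For the converse we reverse this description.

\begin{Def}
A {\bf matched pair} of weight $c$ consists of two complex structures $J_1,J_2$ on $M$ and of $J_j$-meromorphic $2$-forms $\Omega_j$ of weight $c$ on $\tM$, without zeros, with the same polar set and the same imaginary part $\Theta$. Its {\bf quadratic form} is defined outside the poles by $g(X,X)=\re\Omega_2(X,J_1X)$.
\end{Def}

\begin{Lem}\label{Dict}
Suppose that the quadratic form of a matched pair extends to a Riemannian metric $g$ on $\tM$. Then $([g],J_1,J_2)$ is a bihermitian structure on $M$, and its divisor is given by the poles of $\Omega_1$.
\end{Lem}
\pf Outside the poles $\re\Omega_j=\Theta(J_j\cdot,\cdot)$, so that
$$g(X,X)=\Theta(J_2X,J_1X)=\re\Omega_2(X,J_1X)=-\re\Omega_1(X,J_2X).$$
Hence $g$ is invariant under $J_1$ and $J_2$, and $J_2\ne\pm J_1$ outside the poles. Both structures define the orientation of $\Theta^2$.

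Where $J_2\ne\pm J_1$, the real $2$-forms which are anti-invariant under both structures are the multiples of $\Theta_g$. Since $\Theta_g(J_2X,J_1X)=g(X,X)$, we get $\Theta=\Theta_g$. If $e^fg$ is the metric with opposite Lee forms, then $e^f\Omega_1$ is meromorphic as well. So the real function $f$ is constant, and the assertion on the divisor follows.\fin

In the next lemma $2$-forms are viewed as maps from vectors to covectors. If $\Omega$ is meromorphic without zeros and $\Theta=\im\Omega$, then $\Theta^{-1}$ is a constant multiple of the imaginary part of the holomorphic bivector $\Omega^{-1}$. So $\Theta^{-1}$ is smooth, and it vanishes exactly on the poles of $\Omega$.

\begin{Lem}\label{Shift}
Let $\Omega$ be a meromorphic $2$-form without zeros on a complex surface $(U,J)$. Let $B$ be a smooth closed real $2$-form with $(\Omega+B)^2=0$. Then $J'=J+\Theta^{-1}B$ is a complex structure on $U$, for which $\Omega+B$ is meromorphic, without zeros and with the same polar set as $\Omega$.
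\end{Lem}
\pf Outside the poles, $\Omega'=\Omega+B$ is closed, $\Omega'^2=0$ and $\Omega'\wedge\bar\Omega'=2\Theta^2\ne0$. So $\Omega'$ is a holomorphic symplectic form for a unique complex structure $J'$, characterized by $\re\Omega'=\Theta J'$. This gives $J'=J+\Theta^{-1}B$, which is smooth on $U$, hence a complex structure on $U$ by density. The bivector $\Omega'^{-1}$ is a constant multiple of the $(2,0)$-part of $\Theta^{-1}$ for $J'$. It is therefore smooth, holomorphic by density, and it vanishes exactly where $\Theta^{-1}$ does.\fin

\subsection{The deformation lemma}

The following statement contains the constructions of \cite{ABD} and \cite{CG} in the form that we need. The idea of deforming one complex structure with the help of a Poisson bivector goes back to \cite{AGG,H,Go}.

\begin{Lem}[Deformation lemma]\label{Deform}
Let $(J_1,\Omega_1)$, $(J_2,\Omega_2)$ be a matched pair of weight $c$ whose quadratic form extends to a smooth form $g_0\ge0$ on $\tM$. Suppose that $H^2((M,J_2),L_c)=0$. Suppose also that there is a closed real form $\beta$ of weight $c$, of type $(1,1)$ for $J_2$, such that $\beta(X,J_1X)>0$ for all non-zero $X\in\ker g_0$. Then $(M,J_1)$ carries a bihermitian structure whose divisor is given by the poles of $\Omega_1$.
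\end{Lem}
\pf Types are taken with respect to $J_2$. Choose hermitian metrics on $(M,J_2)$ and on $L_c$. For a $(0,2)$-form $\tau$ of weight $c$ and for $\eps\in\RR$ put
$$B=\eps\beta+2\re\,(d\bar\partial^*\tau).$$
This is a closed real form of weight $c$, and $B^{0,2}=\bar\partial\bar\partial^*\tau$. For a $4$-form $\nu$, let $\nu/\Omega_2$ be the $(0,2)$-form whose product with $\Omega_2$ is $\nu$. Division by $\Omega_2$ is a smooth bundle map on all of $\tM$, because $\Omega_2$ has no zeros. The equation $(\Omega_2+B)^2=0$ becomes
\begin{equation}\label{PDE}
2\,\bar\partial\bar\partial^*\tau+B^2/\Omega_2=0 .
\end{equation}
Both terms have weight $c$, so this is an equation on the compact manifold $M$.

By the vanishing hypothesis, the Laplacian $\bar\partial\bar\partial^*:C^{2,1/2}\to C^{0,1/2}$ on $L_c$-valued $(0,2)$-forms is an isomorphism. The second term of (\ref{PDE}) is quadratic in $(\eps,\tau)$. For small $\eps$, the implicit function theorem gives a solution $\tau_\eps$ which is $O(\eps^2)$ in $C^{2,1/2}$. The equation is elliptic at this small solution, so $\tau_\eps$ is smooth.

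The corresponding form is $B_\eps=\eps\beta+O(\eps^2)$. By Lemma \ref{Shift}, $\Omega_2+B_\eps$ is meromorphic for the complex structure $J_2+\Theta^{-1}B_\eps$, which is $\gamma$-invariant. Together with $(J_1,\Omega_1)$ it forms a matched pair, whose quadratic form is
$$g_0(X,X)+B_\eps(X,J_1X)=g_0(X,X)+\eps\beta(X,J_1X)+O(\eps^2).$$
This form is smooth on $\tM$, and it is positive definite for small $\eps>0$ by Lemma \ref{Compact}. We conclude by Lemma \ref{Dict}.\fin

\begin{Cor}[cf.\ \cite{CG}]\label{BlowUp}
Let $D$ be the divisor of a bihermitian structure of weight $1$ on a surface $S$ of class VII. Let $\Pi:S'\to S$ be the blow-up of any point $x$ of $D$, with exceptional curve $E$. Then $\Pi^*D-E$ is the divisor of a bihermitian structure of weight $1$ on $S'$.
\end{Cor}
\pf Changing the sign of $J_2$ if necessary, we may assume that $p(x)=1$. By (\ref{ident}), $B=\Omega_2-\Omega_1$ is smooth and closed near $x$. The form $\Pi^*\Omega_1$ has no zeros, and its polar divisor is $\Pi^*D-E$. By Lemma \ref{Shift}, applied to $\Pi^*\Omega_1$ and $\Pi^*B$, the structure $\Pi^*J_2$ extends across $E$ to a complex structure $J_2'$. We obtain a matched pair on $S'$ whose quadratic form is $\Pi^*g$, with kernel $TE$.

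Since $\Pi^*B$ annihilates $TE$, the structure $J_2'$ agrees on $TE$ with the complex structure of $S'$. So $E$ is a $J_2'$-holomorphic curve with $E^2=-1$. For $J_2'$, the line bundle $\mathcal O(-E)$ has a metric whose curvature form $\beta$ is positive on $TE$. Finally $H^2(\mathcal O)=0$ for $J_2'$, because $b^+=0$. Lemma \ref{Deform} applies.\fin

\subsection{Disconnected anticanonical divisors}

We now treat case a) for minimal surfaces. We shall twice use the following remark.
\begin{quote}
$(\ast)$ If $D$ is anticanonical and the divisor $D'$ of a bihermitian structure satisfies $D'\ge D$, then $D'=D$ and the weight is $1$.
\end{quote}
Indeed, let $\Omega$ be a meromorphic $2$-form on $S$ with divisor $-D$. The function $\Omega/\Omega_1$ is holomorphic on $\tS$, and its weight is at least $1$ by Proposition \ref{Nec}. So it is constant by Lemma \ref{Hartogs}.

\begin{Lem}[cf.\ \cite{SU}]\label{HopfGK}
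Let $S$ be a Hopf surface with an anticanonical divisor $D\ge0$ having at least two connected components. Then $\pi_1(S)$ is diagonal in suitable coordinates, and $D$ is the divisor of a bihermitian structure of weight $1$.
\end{Lem}
\pf 1) Since $S$ contains two curves, the central contraction $F$ is diagonal. The divisor $D$ is given by an entire function $f$ with $f\circ F=\alpha_1\alpha_2f$. Comparing monomials, we find two possibilities. Either $\alpha_1=\alpha_2$ and $f$ is a quadratic form, or $f=z_2(az_1+bz_2^m)$, where $b=0$ unless $\alpha_1=\alpha_2^m$. As $\{f=0\}$ is reducible, a change of coordinates commuting with $F$ gives $f=z_1z_2$.

Since $D$ is disconnected, every element of $\pi_1(S)$ preserves each axis. So it has the form $(u_1z_1,u_2z_2)$ with $u_j$ entire. It commutes with $F$, whence $u_j\circ F=u_j$, and the $u_j$ are constant.

2) Put $a_j=-\log|\alpha_j|$ and write $z_j=e^{a_jr}w_j$ with $(r,w)\in\RR\times S^3$. Every element of $\pi_1(S)$ has a power in $\langle F\rangle$. Hence $\pi_1(S)$ lies in the group $\Gamma$ of diagonal maps generated by the translations of $r$ and the rotations of $w_1$ and $w_2$. Consider the $\Gamma$-invariant hermitian metric
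\begin{align*}
g&=a_2e^{-2a_1r}|dz_1|^2+a_1e^{-2a_2r}|dz_2|^2\\
&=a_2|dw_1|^2+a_1|dw_2|^2+a_1a_2\bigl(a_1|w_1|^2+a_2|w_2|^2\bigr)dr^2 .
\end{align*}
The map $\iota(r,w_1,w_2)=(-r,w_1,\bar w_2)$ is an orientation-preserving isometry which normalizes $\Gamma$. So $J_2=\iota^*J_1$ is orthogonal and descends to $S$. On $\{z_1=0\}$ the map $\iota$ is $z_2\mapsto1/z_2$, hence $J_2=J_1$ there. On $\{z_2=0\}$ it is $z_1\mapsto1/\bar z_1$, hence $J_2=-J_1$ there. By connectedness $J_2\neq\pm J_1$ somewhere, and we conclude by $(\ast)$.\fin

On a parabolic Inoue surface, the sum of the elliptic curve $E$ and of the cycle of rational curves $C$ is anticanonical.

\begin{Lem}\label{Parab}
For every $n\ge1$ and every $t\in\CC$ with $0<|t|<1$, the surface $S_{n,t}$ carries an anti-self-dual bihermitian structure of weight $1$ with divisor $E+C$.
\end{Lem}
\pf 1) We recall LeBrun's construction \cite{L1,L2}. Let $\mathcal H=\{(\zeta,y)\in\CC\times\RR\mid y>0\}$, with the hyperbolic metric $g_{\mathcal H}=(|d\zeta|^2+dy^2)/y^2$. Put
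$$q_j=(0,|t|^{j/n})\quad(j\in\ZZ),\qquad V=1+\sum_{j\in\ZZ}\frac1{e^{2\,{\rm dist}(\cdot,q_j)}-1}.$$
Over $\mathcal H\setminus\{q_j\}_{j\in\ZZ}$ there is a circle bundle $Y_0$ with a connection form $\vartheta$ of curvature $*dV$. The metric
$$g=y^2\,(V g_{\mathcal H}+V^{-1}\vartheta^2)$$
is scalar-flat K\"ahler, hence anti-self-dual, for the complex structure $J_1$ whose $(1,0)$-forms are spanned by $d\zeta$ and $V\,dy/y+i\vartheta$. Add to $Y_0$ one point over each $q_j$, and one point over each $(\zeta,0)$ with $\zeta\ne0$. The result is a smooth $4$-manifold $Y$, to which the K\"ahler structure and the circle action extend. The function $\zeta$ is holomorphic on $Y$, and $y^2/2$ is a moment map, hence smooth. All this depends only on $n$ and $|t|$.

2) The maps
$$\gamma_0(\zeta,y)=(t\zeta,|t|y),\qquad \iota_0(\zeta,y)=\frac{(\bar\zeta,y)}{|\zeta|^2+y^2}$$
are orientation-preserving isometries of $\mathcal H$ which permute the $q_j$, and $\iota_0\gamma_0\iota_0^{-1}=\gamma_0^{-1}$. The base of $Y_0$ is simply connected, so they lift to automorphisms $\gamma$ and $\iota$ of $(Y_0,\vartheta)$. The lifts are isometries of $g/(|\zeta|^2+y^2)$, which is a smooth metric on $Y$, and so they extend to isometries of $Y$.

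Every lift of $\gamma_0^{\pm1}$ preserving $\vartheta$ preserves $J_1$. This applies to $\gamma$ and to $\iota\gamma\iota^{-1}$, so $\gamma$ preserves both $J_1$ and $J_2=\iota^*J_1$. The group $\langle\gamma\rangle$ acts freely, properly and cocompactly on $Y$, since it does so on $Y/S^1=(\CC\times[0,\infty))\setminus\{0\}$. Let $S'=(Y,J_1)/\langle\gamma\rangle$.

The structure $J_1$ maps the generator of the circle action to a horizontal vector pointing away from the ideal point $\infty$. The structure $J_2$ maps it to one pointing away from $0$. These two directions are opposite on the axis $\zeta=0$, become equal as $y\to0$ with $\zeta\ne0$ fixed, and are not collinear elsewhere. So $S'$ carries an anti-self-dual bihermitian structure whose divisor contains the images of $\{\zeta=0\}$ and $\{y=0\}$.

3) It remains to identify $S'$. The group $\pi_1(Y_0)$ is generated by the fibre, which is contractible in $Y$. Hence $Y$ is simply connected and $b_1(S')=1$. The divisor of $\zeta$ is the reduced infinite chain of rational curves lying over the segments $[q_j,q_{j+1}]$, so these curves have self-intersection $-2$. They are the only compact curves of $Y$, because the other fibres of $\zeta$ are irreducible and not compact.

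Thus $S'$ is minimal and contains a cycle $C$ of $n$ rational curves with $C^2=0$; in particular it is of class VII$_0^+$. It also contains the elliptic curve $\{y=0\}/\langle\gamma\rangle$. By Enoki's theorem \cite{E}, a surface of class VII$_0^+$ with a non-zero divisor of square zero is an Enoki surface. So $S'=S_{n,t'}$ for some $t'$. By Lemma \ref{Hartogs} applied to $\zeta$, the map $\gamma$ is the contracting generator. The functions $\zeta$ and $z_2$, of complex weights $t$ and $t'$, have the same divisor on $Y$. By the same lemma their quotient is constant, whence $t'=t$. We conclude by $(\ast)$.\fin

\begin{Rem}\label{RemFP}{\rm
Proposition 3.4 of \cite{FP2} (arXiv version) asserts that an anti-self-dual bihermitian structure on $S_{n,t}$ forces $t$ to be real, which disagrees with Lemma \ref{Parab}. The argument given there takes as biholomorphic the two complex structures which agree along the cycle. In the example above these are $J_1$ and $-J_2$. The function $\zeta/(|\zeta|^2+y^2)$ is holomorphic for $-J_2$, and $\gamma^{-1}$ multiplies it by $\bar t$. So the two surfaces are $S_{n,t}$ and $S_{n,\bar t}$: they are conjugate, and in general not biholomorphic.}
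\end{Rem}

\subsection{The classification}

\noindent Proof of Theorem \ref{ThB}: The conditions are necessary by Proposition \ref{Nec}.

1) Suppose that b) holds, with a form $\Omega$ of weight $c<1/k(S)$. Two copies of $(J_1,\Omega)$ form a matched pair with $g_0=0$. By Theorem \ref{ThA} there is a K\"ahler form $\beta$ of weight $c$, and $H^2(S,L_c)=0$ by Lemma \ref{Hartogs}. Lemma \ref{Deform} gives a bihermitian structure with divisor $D$.

2) Suppose that a) holds. We construct a structure of weight $1$. Let $\Pi:S\to S'$ contract an exceptional curve $E$ to a point $x$. Then $D'=\Pi_*D$ is anticanonical and $D=\Pi^*D'-E$, so $x$ lies on $D'$. If $D'$ has multiplicity one at $x$, the supports of $D$ and $D'$ are homeomorphic. Otherwise the support of $D$ is the inverse image of that of $D'$. In both cases they have the same number of connected components. By Corollary \ref{BlowUp} we may therefore assume that $S$ is minimal.

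Hopf surfaces are covered by Lemma \ref{HopfGK}, so let $S$ be a Kato surface. In class VII$_0^+$, a NAC divisor is effective and its support contains every irreducible curve which meets it \cite{D3}. Hence the union of all the curves of $S$ is disconnected. This happens only for parabolic Inoue surfaces and even Inoue--Hirzebruch surfaces \cite{D1,D2}.

In the first case $D=E+C$, since $S$ has no non-constant meromorphic function, and Lemma \ref{Parab} applies. In the second case we use the theorem of Fujiki and Pontecorvo \cite[Theorem 7.5]{FP1}: every even Inoue--Hirzebruch surface carries an anti-self-dual bihermitian structure. Its divisor is numerically equivalent to $D$, hence equal to $D$, because the intersection matrix of the curves is negative definite. Its weight is $1$ by $(\ast)$.\fin

\noindent Proof of Corollary \ref{CorList}: As in the preceding proof, conditions a) and b) are preserved by blowing down, and by blowing up a point of $D$; no other point can be blown up. It remains to examine the minimal surfaces.

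For Hopf surfaces, a) implies that $\pi_1(S)$ is diagonal, by Lemma \ref{HopfGK}. The form $dz_1\wedge dz_2/(z_1z_2)$ gives the converse. Among Enoki surfaces only the parabolic Inoue surfaces have a NAC divisor \cite{D3}, and they satisfy a). On an Inoue--Hirzebruch surface, the only divisor numerically equivalent to $-K_S$ is the polar divisor of $dz_1\wedge dz_2/(z_1z_2)$. In the even case this form has weight $1$ and there are two cycles, so a) holds. In the odd case it has weight $-1$, and by Lemma \ref{Hartogs} no form of positive weight has the same divisor.

Let $S$ be intermediate. Its curves are rational and their union is connected, so only b) can occur. A form as in b) reads $f\,z_2^{-m}dz_1\wedge dz_2$ on $\BB$, with $f$ holomorphic and nowhere zero. Since
$$F^*(z_2^{-m}dz_1\wedge dz_2)=k\lambda\;z_2^{\,s+k-1-km}\,dz_1\wedge dz_2,$$
we get $s=(k-1)(m-1)$ and, evaluating at the origin, $c=k\lambda$. Conversely, suppose that $s=(k-1)(m-1)$. Then $z_2^{-m}dz_1\wedge dz_2$ induces a meromorphic form of complex weight $k\lambda$ on $\tS$. The opposite of its divisor descends to a NAC divisor on $S$, which is effective. So b) holds if and only if $(k-1)\mid s$ and $0<k\lambda<1/k$.\fin

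\noindent Proof of Corollary \ref{CorASD}: Necessity is proved in \cite{D3}. Existence follows from Lemma \ref{Parab} and from \cite[Theorem 7.5]{FP1}.\fin

\begin{Rem}{\rm
On the intermediate surfaces of Corollary \ref{CorList}, one can choose $J_2$ isotopic to $J_1$, by the flow construction of Hitchin \cite{H}. Let $u$ be the potential of Proposition \ref{Potential} for the weight of $\Omega$, and let $X$ be the real vector field defined by $\Omega(X,\cdot)=-i\partial u$. It is $\gamma$-invariant. It is smooth, since $\partial u$ has logarithmic poles along $\tR$, where $\Omega^{-1}$ vanishes. Its flow $\phi_\eps$ satisfies $\phi_\eps^*\Omega=\Omega+\int_0^\eps\phi_\tau^*\omega(u)\,d\tau$. The integral can serve as $B_\eps$ in the proof of Lemma \ref{Deform}, and then $J_2=\phi_\eps^*J_1$.}
\end{Rem}

\begin{thebibliography}{99}

\bibitem{A} V.~Apostolov, Bihermitian surfaces with odd first Betti number, {\it Math. Z.} 238 (2001).

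\bibitem{ABD} V.~Apostolov, M.~Bailey, G.~Dloussky, From locally conformally K\"ahler to bi-Hermitian structures on non-K\"ahler complex surfaces, {\it Math. Res. Lett.} 22 (2015).

\bibitem{AD1} V.~Apostolov, G.~Dloussky, Bihermitian metrics on Hopf surfaces, {\it Math. Res. Lett.} 15 (2008).

\bibitem{AD2} V.~Apostolov, G.~Dloussky, Locally conformally symplectic structures on compact non-K\"ahler complex surfaces, {\it Int. Math. Res. Not.} (2016).

\bibitem{AD3} V.~Apostolov, G.~Dloussky, Twisted differentials and Lee classes of locally conformally symplectic complex surfaces, {\it Math. Z.} 303 (2023); arXiv:2204.02122.

\bibitem{AGG} V.~Apostolov, P.~Gauduchon, G.~Grantcharov, Bihermitian structures on complex surfaces, {\it Proc. London Math. Soc.} 79 (1999); corrigendum, 92 (2006).

\bibitem{Br} M.~Brunella, Locally conformally K\"ahler metrics on Kato surfaces, {\it Nagoya Math. J.} 202 (2011).

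\bibitem{CG} G.~R.~Cavalcanti, M.~Gualtieri, Blowing up generalized K\"ahler 4-manifolds, {\it Bull. Braz. Math. Soc.} 42 (2011).

\bibitem{D1} G.~Dloussky, Structure des surfaces de Kato, {\it M\'em. Soc. Math. France} 14 (1984).

\bibitem{D2} G.~Dloussky, Une construction \'el\'ementaire des surfaces d'Inoue-Hirzebruch, {\it Math. Ann.} 280 (1988).

\bibitem{D3} G.~Dloussky, On surfaces of class VII$_0^+$ with numerically anticanonical divisor, {\it Amer. J. Math.} 128 (2006); arXiv:math/0406387.

\bibitem{DO} G.~Dloussky, K.~Oeljeklaus, Vector fields and foliations on compact surfaces of class VII$_0$, {\it Ann. Inst. Fourier} 49 (1999).

\bibitem{E} I.~Enoki, Surfaces of class VII$_0$ with curves, {\it T\^ohoku Math. J.} 33 (1981).

\bibitem{Fa} C.~Favre, Classification of 2-dimensional contracting rigid germs and Kato surfaces I, {\it J. Math. Pures Appl.} 79 (2000).

\bibitem{FP1} A.~Fujiki, M.~Pontecorvo, Anti-self-dual bihermitian structures on Inoue surfaces, {\it J. Differential Geom.} 85 (2010).

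\bibitem{FP2} A.~Fujiki, M.~Pontecorvo, Bi-Hermitian metrics on Kato surfaces, {\it J. Geom. Phys.} 138 (2019); arXiv:1607.00192.

\bibitem{GO} P.~Gauduchon, L.~Ornea, Locally conformally K\"ahler metrics on Hopf surfaces, {\it Ann. Inst. Fourier} 48 (1998).

\bibitem{Go} R.~Goto, Unobstructed K-deformations of generalized complex structures and bi-Hermitian structures, {\it Adv. Math.} 231 (2012).

\bibitem{H} N.~Hitchin, Bihermitian metrics on del Pezzo surfaces, {\it J. Symplectic Geom.} 5 (2007).

\bibitem{Ki} J.~F.~C.~Kingman, A convexity property of positive matrices, {\it Quart. J. Math. Oxford} 12 (1961).

\bibitem{Ko} K.~Kodaira, On the structure of compact complex analytic surfaces II, {\it Amer. J. Math.} 88 (1966).

\bibitem{L1} C.~LeBrun, Explicit self-dual metrics on $\CC P_2\#\cdots\#\CC P_2$, {\it J. Differential Geom.} 34 (1991).

\bibitem{L2} C.~LeBrun, Anti-self-dual Hermitian metrics on blown-up Hopf surfaces, {\it Math. Ann.} 289 (1991).

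\bibitem{Li} X.~Li, On classification of class VII surfaces, preprint, arXiv:2612.13323.

\bibitem{OT} K.~Oeljeklaus, M.~Toma, Logarithmic moduli spaces for surfaces of class VII, {\it Math. Ann.} 341 (2008).

\bibitem{O} OpenAI, Global spherical shells on minimal surfaces of class VII, preprint (2026), github.com/openai/math.

\bibitem{P} M.~Pontecorvo, Complex structures on Riemannian four-manifolds, {\it Math. Ann.} 309 (1997).

\bibitem{SU} J.~Streets, Y.~Ustinovskiy, Classification of generalized K\"ahler--Ricci solitons on complex surfaces, {\it Comm. Pure Appl. Math.} 74 (2021).

\bibitem{T} A.~Teleman, Projectively flat surfaces and Bogomolov's theorem on class VII$_0$ surfaces, {\it Internat. J. Math.} 5 (1994).

\end{thebibliography}

\end{document}
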